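\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\CN}{{\mathcal N}}
\newcommand{\CE}{{\mathcal E}}
\newcommand{\CB}{{\mathcal B}}
\newcommand{\CH}{{\mathcal H}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\BF}{{\mathbb F}}
\newcommand{\BN}{{\mathbb N}}
\newcommand{\BE}{{\mathbb E}}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}

\begin{document}

\title{On Vojta's $1+\varepsilon$ Conjecture in Positive Characteristic}
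\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

P. Vojta \cite{V1}, \cite{V2} proposed a bound for the canonical degree of a curve on a fibred surface in terms of its geometric genus. We state it in the log form given by X. Chen \cite{C}. Let $\pi: X\to B$ be a morphism from a smooth projective surface to a smooth projective curve over an algebraically closed field $k$, let $K=k(B)$, and let $D\subset X$ be a reduced effective divisor. We assume that the generic fiber $X_K$ is smooth and geometrically connected and that $D_K$ is \'etale over $K$. A {\it multi-section\/} will mean an irreducible curve $C\not\subset D$ that is finite and separable over $B$. We write $\nu:\wt C\to X$ for its normalization, $g(C)$ for the genus of $\wt C$, $i_X(C,D)$ for the number of points of $\nu^{-1}(D)$, and $\deg C = X_b\cdot C$.

\begin{conj}[$1+\varepsilon$ Conjecture]\label{CONJ}
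For every $\varepsilon>0$ there is a constant $N$ such that all multi-sections $C$ satisfy
\begin{equation}\label{E1}
(\omega_{X/B}+D)\cdot C\le (1+\varepsilon)\big(2g(C)-2+i_X(C,D)\big)+N\deg C .
\end{equation}
\end{conj}

\begin{rem}\label{REM1}
A multi-section is the closure of a point $P\in X_K(K^s)$, where $K^s$ is the separable closure of $K$. The height and the discriminant of $P$ are
\[
h(P)=\frac{\omega_{X/B}\cdot C}{\deg C}\quad\text{and}\quad \Delta(P)=\frac{2g(C)-2}{\deg C}.
\]
For $D=0$ the conjecture says that $h(P)\le(1+\varepsilon)\Delta(P)+N$. Over number fields one usually asks for this only for points of bounded degree.
\end{rem}

In characteristic $0$, Vojta \cite{V2} obtained the coefficient $2+\varepsilon$, and the conjecture was proved by K. Yamanoi \cite{Y} and M. McQuillan \cite{M}; see also \cite{Ga}. Chen \cite{C} gave a proof using Bergman metrics. Recently K. Liu, L. Zhang and S. Zhang \cite{LZZ} showed that one can take $N=O(1/\varepsilon)$. These proofs of \eqref{E1} all use complex analysis.

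From now on $k$ has characteristic $p>0$. Then \eqref{E1} needs an exceptional set. For example, if $D\subset\PP^1\times\PP^1$ is given by $y=0,1,\infty,t$, then for $\varepsilon<1$ it fails for the sections $y=t^{p^n}$. M. Kim \cite{K} proved the height inequality with coefficient $2g(X_K)-2+\varepsilon$ when the Kodaira--Spencer class is nonzero, and with $2+\varepsilon$ when it has maximal rank. A version of the conjecture with a deformation-theoretic hypothesis on $X$ is discussed in \cite{KTV}. We know of no earlier result with coefficient $1+\varepsilon$ for algebraic points on an arbitrary curve in characteristic $p$.

The sections in the example solve the equation $dy/dt=0$. This suggests leaving $X$ arbitrary and excluding the solutions of one differential equation. Fix separating elements $t$ of $K/k$ and $y$ of $K(X_K)/K$. Let
\[
\tau=\sum_{j\ge0} z^j\partial_j: K^s\to K^s[[z]],\qquad \partial_0=\mathrm{id},\quad \tau(t)=t+z,
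\]
be the Taylor homomorphism over $k$, so that the $\partial_j$ are the Hasse derivatives. A {\it differential equation\/} is a nonzero polynomial $\Phi\in K[Y_0,\dots,Y_r]$. We say that $P$, or its closure $C$, {\it solves\/} $\Phi$ if $y(P)=\infty$ or
\[
\Phi\big(y(P),\partial_1y(P),\dots,\partial_ry(P)\big)=0 .
\]
Coefficients in $K(X_K)$ would give nothing new, as one sees by taking a norm. So by the chain rule our statements do not depend on $t$ and $y$.

We also need to count the wild branches of $C$. For $x\in\wt C$, let $e_x$ be the ramification index over $B$, let $\delta_x$ be the $\delta$-invariant of the single branch of $C$ given by $x$, and let $i_x=\min(1,\ord_x\nu^*D)$. Let $B^\circ\subset B$ be the open set over which $X$ is smooth and $D$ is \'etale. Call $x$ {\it special\/} if it lies over $B^\circ$, $p\nmid e_x$, and either $e_x>1$ or $i_x=1$. The {\it contact order\/} $m_x$ of a special point is $\ord_x\nu^*D$ if $i_x=1$. Otherwise it is the largest intersection multiplicity of the branch with a formal section of $\pi$. Put $w(C)=\sum_x w_x$, where
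\[
w_x=\begin{cases}
2\delta_x+\ord_x\nu^*D-i_x&\text{if } p\mid e_x,\\
\deg C-1&\text{if $x$ is special and } p\mid m_x,\\
0&\text{otherwise.}
\end{cases}
\]
A smooth branch that is not tangent to $D$ has $w_x=0$, even if it is wildly ramified over $B$ or tangent to other branches. Our main result is

\begin{thm}\label{THM1}
For every $\varepsilon>0$ and $d_0\ge1$ there are a differential equation $\Phi$ and a constant $N$ such that
\begin{equation}\label{E2}
(\omega_{X/B}+D)\cdot C\le (1+\varepsilon)\big(2g(C)-2+i_X(C,D)+w(C)\big)+N\deg C
\end{equation}
for all multi-sections $C$ of degree at most $d_0$ that do not solve $\Phi$.
\end{thm}

\begin{cor}\label{COR}
Outside the solutions of one differential equation, \eqref{E1} holds
\begin{enumerate}
\item for every $p$, for all multi-sections of degree at most $d_0$ with $w(C)=0$; these include all sections and all immersed curves transverse to $D$;
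\item for all multi-sections of degree at most $d_0$, provided that
\[
p>(d_0-1)(2d_0+1)(1+1/\varepsilon).
\]
\end{enumerate}
\end{cor}

The bound on $p$ in (2) does not depend on $X$, $B$ or $D$. In characteristic $0$ no bound on the degree is needed. In characteristic $p$ the conjecture is false without one, and the best coefficient valid for all families is exactly Vojta's original one.

\begin{thm}\label{THM2}
\ 
\begin{enumerate}
\item Outside the solutions of one differential equation, \eqref{E1} holds in all degrees with $1+\varepsilon$ replaced by $2+\varepsilon$.
\item For every prime $p$ and every $0<c<2$ there is a family $X\to\PP^1$ over $\ol\BF_p$ with the following property. For every differential equation $\Phi$, the function $h(P)-c\,\Delta(P)$ is unbounded above on the points $P\in X_K(K^s)$ that do not solve $\Phi$.
\end{enumerate}
\end{thm}

Part (1) is the argument of \cite{V2} and \cite{K}; the new statement is part (2). We do not know whether $w(C)$ can be removed from \eqref{E2} when $p$ is small compared with $d_0^2/\varepsilon$.

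The proof in \cite{C} takes place on the first jet space. We use jets of large order. The averaging over many orders of jets is due to J.-P. Demailly \cite{D}, and its algebraic treatment by filtrations and the splitting principle is due to B. Cadorel \cite{Ca}. Encoding a truncated counting function by an extra variable goes back to Vojta \cite{V3}. The additional difficulty for algebraic points is that the conjugates of $P$ may satisfy many differential relations although $P$ satisfies none. We handle this by a zero estimate, Lemma \ref{LEMZERO}, which needs no information about those relations. Theorem \ref{THM2}(2) comes from moving graphs of Frobenius by Hecke correspondences.

\section{Reduction to a Statement on Jets}

Put $H=\omega_{X/B}+D$. If $H\cdot X_b\le0$, then $H$ is anti-ample or trivial on $X_K$. Hence $H\cdot C\le O(\deg C)$ and all our inequalities are trivial. So we assume that $H\cdot X_b>0$. Let $\rho_x$ be the exponent of the different of $\wt C\to B$ at $x$.

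\begin{lem}\label{LEMSUM}
For multi-sections of a given degree $d$,
\[
\sum_{x\ \mathrm{special}} m_x\le C^2+H\cdot C\le(2d+1)H\cdot C+O(1).
\]
\end{lem}

\begin{proof}
By adjunction, $C^2+\omega_{X/B}\cdot C\ge\sum_x(\rho_x+2\delta_x)$. Let $x$ be special with $i_x=0$. Write the branch as $(s^e,\varphi(s))$ in local coordinates, the first of which comes from $B$. Then $m_x$ is the first exponent in $\varphi$ not divisible by $e=e_x$, and
\[
\rho_x+2\delta_x=\sum_{\epsilon^e=1,\ \epsilon\ne1}\ord_s\big(\varphi(s)-\varphi(\epsilon s)\big)\ge m_x .
\]
This gives the first inequality. The Hodge index theorem gives $(C-dH/(H\cdot X_b))^2\le0$. Since $H\cdot C$ is bounded below, the second follows.
\end{proof}

Corollary \ref{COR} now follows from Theorem \ref{THM1}. Part (1) is immediate. In part (2) we have $p>d_0$, so no $e_x$ is divisible by $p$, and
\[
w(C)\le \frac{(d_0-1)(2d_0+1)}{p}\,H\cdot C+O(1).
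\]
The fraction is less than $\varepsilon/(1+\varepsilon)$. Apply \eqref{E2} with a sufficiently small $\varepsilon'$ and move this term to the left.

\subsection{Charts}\label{SSCHARTS}

We work along an ultrafilter on an index set, as in the theory of globally valued fields \cite{BDHS}. An object may depend on the index unless it is called {\it fixed}. Assertions are meant for almost all indices, and $\lim$, $O$ and $o$ refer to the ultrafilter.

Let $h\to\infty$ be a real number, and let $L/K$ be a separable extension of bounded degree and of genus $O(h)$. For a place $v$ of $L$ over $b\in B$, let $|\cdot|_v$ extend $\exp(-\ord_b)$. For a function $f$ on the places put
\[
\int f=\frac1{[L:K]}\sum_v e_vf(v).
\]
Let $\Omega$ be the ultraproduct of the fields $L$; the $\partial_j$ act on it. The elements $a$ with $\int\log^+|a|=O(h)$ form a subfield $\Omega_h\supset K$.

Let $V$ be a fixed smooth $K$-variety of dimension $n\ge2$, and let $\xi\in V(\Omega_h)$. A {\it chart\/} $\alpha$ consists of fixed \'etale coordinates $x^\alpha_1,\dots,x^\alpha_n$ on a neighborhood of $\xi$, together with scale factors $c^\alpha_1,\dots,c^\alpha_n\in\Omega_h^*$. An {\it atlas\/} is a finite set of charts, together with a partition of the places of $L$ into sets $\Sigma_\alpha$, such that
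\begin{equation}\label{EATLAS}
\int_{\Sigma_\alpha}\log^+\left|\frac{\partial_j(x_i^\alpha(\xi))}{c_i^\alpha}\right|=o(h)
\quad\text{for all $\alpha$, $i$ and each fixed $j\ge1$.}
\end{equation}
An atlas defines norms on the $L$-vector space $T_\xi V$ by
\[
\|\zeta\|_v=\max_i|dx_i^\alpha(\zeta)/c_i^\alpha|_v\qquad(v\in\Sigma_\alpha).
\]
The {\it degree\/} of a one-dimensional subquotient with generator $\zeta$ is $-\int\log\|\zeta\|$, taken with the induced norms.

\begin{prop}\label{PROP}
Suppose that two fixed functions on $V$, regular at $\xi$, have values $f_1,f_2\in\Omega$ such that the elements $\partial_jf_1,\partial_jf_2$ $(j\ge1)$ are algebraically independent over $K$. Given an atlas and a full flag
\[
T_\xi V=T_1\supset T_2\supset\dots\supset T_n\supset T_{n+1}=0,
\]
let $\sigma_i$ be the degree of $T_i/T_{i+1}$. Suppose that
\[
\sigma_i\le-\mu h+o(h)\quad(i<n)\qquad\text{and}\qquad\sigma_n\le\mu'h+o(h)
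\]
for fixed real numbers $\mu$ and $\mu'\ge0$. Then $\mu\le\mu'$.
\end{prop}

We prove this in the next section. The rest of this section deduces Theorem \ref{THM1} from it.

\subsection{An auxiliary function}

Suppose that Theorem \ref{THM1} fails. For each $\Phi$ and $N$, consider the multi-sections of degree at most $d_0$ that violate \eqref{E2} and do not solve $\Phi$. These sets have the finite intersection property, so they lie in an ultrafilter. Along it $\deg C=d$ is constant, $h=H\cdot C\to\infty$, $C$ solves no fixed differential equation, and
\begin{equation}\label{EVIOL}
2g(C)-2+i_X(C,D)+w(C)\le h/(1+\varepsilon).
\end{equation}

Fix $\eta>0$. By Lemma \ref{LEMSUM}, $\lim h^{-1}\sum_{m_x\le M}m_x$ is a bounded nondecreasing function of the fixed integer $M\ge1$. Fix $M$ for which it differs from its supremum by less than $\eta$. Let $M'$ be the largest integer $\le h$ with
\begin{equation}\label{ETAIL}
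\sum_{M<m_x\le M'}m_x\le\eta h .
\end{equation}
Then $M'\to\infty$, so only $o(h)$ special points have $m_x>M'$. Let $Z\subset B$ be the image of the other special points, viewed as a reduced divisor. We have $|Z|=O(h)$.

\begin{lem}\label{LEMU}
After enlarging the index set and lifting the ultrafilter, there is $u\in K^*$ of degree $O(h)$ such that $\dv(u)-Z$ is supported on $o(h)$ points and the elements $\partial_jy(P),\partial_ju$ $(j\ge1)$ of the ultraproduct are algebraically independent over $K$.
\end{lem}

\begin{proof}
By Riemann--Roch there is $u_0\in K^*$ of degree $O(h)$ with $\dv(u_0)-Z$ supported on at most $g(B)+1$ points. Take as new indices the pairs $(C,u_0\gamma)$, where $0\ne\gamma\in k[t]$ has degree at most $\sqrt h$. Let $\Psi$ be a fixed nonzero polynomial over $K$ in the derivatives of order at most $r$ of two unknowns. For almost all $C$ it stays nonzero after substituting $y(P)$ for the first unknown. The elements $\tau(u_0t^l)$, $0\le l\le r$, form a basis of $K[z]/z^{r+1}$, so their $k$-span is Zariski dense. Hence for almost all $C$ some allowed $\gamma$ makes $\Psi$ nonzero. It follows that the sets $\{\Psi\ne0\}$ and the preimages of the sets in the old ultrafilter have the finite intersection property.
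\end{proof}

Let $P_1,\dots,P_d$ be the conjugates of $P$, and let $e_0$ be the least common multiple of the integers $\le d$ that are prime to $p$. Put
\[
V=X_K^d\times\mathbb G_m,\qquad \xi=(P_1,\dots,P_d,u^{1/e_0}),\qquad L=K(\xi).
\]
Since $H$ is ample on $X_K$, we have $\xi\in V(\Omega_h)$. The genus of $L$ is $O(h)$ by \eqref{EVIOL} and Castelnuovo's inequality. Viewing $T_PX_K$ as a $K$-vector space of dimension $d$, we have
\[
T_\xi V=(T_PX_K\oplus K)\otimes_KL .
\]
We write elements of $T_PX_K\oplus K$ as $(\zeta,\lambda)$. Here $\lambda=du/u$, and $\zeta$ is regarded as a rational section of $\nu^*\CO(-H)$.

\subsection{Construction of the atlas}

For each fixed $j$ there are fixed constants $c_j(b)\ge0$, almost all zero, such that
\begin{equation}\label{EDER}
\log|\partial_jf|\le c_j(b),\qquad \log|\partial_jg/g|\le j+c_j(b)
\end{equation}
for all $f\in\hO_b$ and all $g\ne0$ in a tame extension of the completion $K_b$. Indeed, the Hasse derivatives with respect to a uniformizer $\varpi$ send $\varpi^a$ to $\binom aj\varpi^{a-j}$ for $a\in\mathbb Z_{(p)}$. We can take $\varpi=t-t(b)$ for almost all $b$, and we use the chain rule at the others.

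Cover $\pi^{-1}(B^\circ)$ by finitely many affine open sets, each with an \'etale coordinate $\varphi$ over $B$ that is also an equation of $D$. Thus $\varphi$ is a unit away from $D$, and $d\varphi/\varphi$ generates $\CO(H)$.

Let $v$ be a place of $L$ over $b$. It distributes the conjugates of $P$ among the points $x\in\wt C$ over $b$, with $e_x$ conjugates belonging to $x$. We choose $e_x$ coordinates on the corresponding factors of $V$. Scale factors are $1$ unless stated otherwise. At the same time we define an $\hO_b$-lattice $\CN_b$ in $(T_PX_K\oplus K)\otimes K_b$, and integers $n_x$ such that $\ord_x\zeta\ge-n_x$ on $\CN_b$.

\smallskip
{\it Type I: $p\mid e_x$, or $x$ lies over $B^\circ$ with $e_x=1$ and $i_x=0$.}
The branch $\Gamma$ at $x$ is an $\hO_b$-point of the scheme $\Div^{e_x}_{X/B}$ of relative effective Cartier divisors. This scheme is smooth over $B$, since a finite scheme has no $H^1$, and its generic fiber is $\Sym^{e_x}X_K$. We use \'etale coordinates over $B$ taken from a fixed finite cover of it. Their values lie in $\hO_b$. The lattice condition is that their differentials be integral, that is, $\zeta\in H^0(\CO_\Gamma(\Gamma))$ at $x$. By adjunction and the conductor formula we can take
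\[
n_x=\rho_x+2\delta_x+\ord_x\nu^*D=\rho_x+i_x+w_x .
\]

{\it Type II: $x$ is special, $m_x\le M'$ and $\ord_bu=1$.}
Put $e=e_x$, $s=u^{1/e}$ and $m=\min(m_x,M)$. Let $\beta$ run over $m,m+1,\dots,m+e-1$, except that the multiple of $e$ in this list is replaced by $0$ if $i_x=0$. By the definition of $m_x$ there are unique $g_\beta\in\hO_b$ with $\varphi(P)=\sum g_\beta s^\beta$. The values of $\varphi$ at the conjugates belonging to $x$ are the sums $\sum g_\beta(\epsilon s)^\beta$ with $\epsilon^e=1$. Solving these linear equations expresses the $g_\beta$ as values of functions on $V$, which we take as coordinates. The lattice condition is that $du$ and all $dg_\beta$ lie in $\hO_b$. We have
\begin{equation}\label{EDPHI}
d\varphi(\zeta)=\sum_\beta\Big(dg_\beta+\frac\beta e\,g_\beta\lambda\Big)s^\beta,\qquad\lambda\in u^{-1}\hO_b .
\end{equation}
Let $Z'$ be the set of $b$ over which there are points of type II and $\beta g_\beta\in u\hO_b$ for all of these points and all $\beta$. Since $\rho_x=e-1$, \eqref{EDPHI} allows us to take
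\[
n_x=\begin{cases}\rho_x+i_x+m_x-m&\text{if } b\notin Z',\\ m_x-m&\text{if } b\in Z'.\end{cases}
\]

{\it Type III: all other points.}
They are tame and there are $o(h)$ of them. For each conjugate $P_l$ belonging to $x$ we use a coordinate $\varphi$ with scale factor $\varphi(P_l)$. Over $B^\circ$ we take $\varphi$ from an open set containing $\nu(x)$. Over the finitely many other $b$ we take it from an open set on whose generic fiber $P$ is $x$-adically bounded. This can be done with bounds independent of $P$, because $X_K$ is projective \cite[\S2.6]{BG}. The lattice condition is $\ord_x\zeta\ge0$, and $n_x=0$.

\smallskip
The last coordinate is $u$. If no point of type II lies over $b$, we give it the scale factor $u$ and impose the lattice condition $\lambda\in\hO_b$. By Lemma \ref{LEMU}, $u$ is a unit at all but $o(h)$ such places.

Since the $P_l$ are distinct, these functions are \'etale coordinates at $\xi$. Only finitely many charts occur, because $\beta<M+d$. Condition \eqref{EATLAS} follows from \eqref{EDER}. So we have an atlas.

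The lattices $\CN_b$ define a vector bundle $\CN$ on $B$. Its norms agree with those of the atlas, except over the $o(h)$ images of points of type III. There they differ by a bounded factor, since the ramification is tame and $d\varphi/\varphi$ generates $\nu^*\CO(H)$ up to a bounded order. Hence degrees can be computed in $\CN$, with error $o(h)$.

\subsection{Proof of Theorem \ref{THM1}}

Let $\CN'\subset\CN$ be the line subbundle $\{\zeta=0\}$. On it, \eqref{EDPHI} gives $dg_\beta=-\beta g_\beta\lambda/e$. So $\lambda$ may have a simple pole at the points of $Z'$ and no other pole. Thus $\deg\CN'=|Z'|$.

A line subbundle of $\CN/\CN'$, pulled back to $\wt C$, has a nonzero map to $\nu^*\CO(-H)(\sum n_xx)$. Its degree is therefore at most $(\sum n_x-h)/d$. Choose a line subbundle of maximal degree, then one of maximal degree in the quotient, and so on. By Riemann--Roch, a bundle of rank two and degree $a$ has a line subbundle of degree at least $a/2-g(B)$. So each degree in this sequence exceeds the previous one by at most $2g(B)$. We obtain a flag with $n=d+1$ and
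\[
\sigma_i\le\frac1d\Big(\sum n_x-h\Big)+o(h)\quad(i<n),\qquad\sigma_n=|Z'|+o(h).
\]
Proposition \ref{PROP} applies by Lemma \ref{LEMU} and gives
\begin{equation}\label{EMAIN}
h\le\sum_xn_x+d\,|Z'|+o(h).
\end{equation}

Over each $b\in Z'$ pick a point $x$ of type II. By \eqref{ETAIL}, at most $\eta h$ of the chosen points have $m_x>M$. If $m_x\le M$, then $g_{m_x}$ is a unit, so $p\mid m_x$. In that case $n_x=0$, $w_x=d-1$ and $\rho_x+i_x\ge1$, so that $n_x+d\le\rho_x+i_x+w_x$. Also $\sum(m_x-m)\le\eta h$, the sum being over the points of type II. Hence \eqref{EMAIN} and Riemann--Hurwitz give
\[
h\le 2g(C)-2+i_X(C,D)+w(C)+(d+1)\eta h+o(h).
\]
For small $\eta$ this contradicts \eqref{EVIOL}. \qed

\section{Proof of Proposition \ref{PROP}}

In this section we use only the data of \ref{SSCHARTS}. We construct many polynomials in the jets of $\xi$ and show by the product formula that they all vanish to high order at these jets. If $\mu>\mu'$, there are too many of them for this to be possible.

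\subsection{Lifts to the jet spaces}

Shrink $V$ so that it is affine and all charts are \'etale on it. Let $F\subset\Omega_h$ be the field generated over $K$ by the coordinates of $\xi$ and the scale factors. The jets of $\xi$ in the chart $\alpha$ are the coefficients of
\[
\xi^\alpha(z)=\left(\frac{\tau(x_i^\alpha(\xi))-x_i^\alpha(\xi)}{c_i^\alpha}\right)_{1\le i\le n}\in z\,\Omega[[z]]^n .
\]
Let $X^\alpha=(X^\alpha_1,\dots,X^\alpha_n)$ be formal variables.

\begin{lem}\label{LEMEIS}
There are mutually compatible substitutions $X^\beta=\phi_{\beta\alpha}(z,X^\alpha)$, given by power series over $F$ without constant term, such that
\begin{enumerate}
\item $\xi^\beta(z)=\phi_{\beta\alpha}(z,\xi^\alpha(z))$;
\item the terms linear in $X^\alpha$ and free of $z$ express the forms $dx^\beta_i/c_i^\beta$ through the forms $dx_i^\alpha/c_i^\alpha$;
\item for some finite set $\{\theta_l\}\subset F$, each coefficient of total degree $m$ is a polynomial over $K$ of degree at most $m$ in the $\theta_l$.
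\end{enumerate}
\end{lem}

\begin{proof}
Let $R=K[V]$. As $x^\alpha$ is \'etale, there is a unique ring homomorphism $R\to R[[z,X]]$ that lifts the identity, equals $\tau$ on $K$, and sends $x^\alpha$ to $x^\alpha+X$. Apply it to $x^\beta$, remove the constant term, evaluate at $\xi$ and rescale. This defines $\phi_{\beta\alpha}$. Uniqueness of lifts gives compatibility, (1) and (2).

Part (3) is Eisenstein's argument. Write $R=K[x^\alpha,w]/(G)$, where the square matrix $\partial G/\partial w$ is invertible in $R$. The increment $\Delta$ of $w$ satisfies an equation $\Delta=\Psi(z,X,\Delta)$. Here $\Psi$ has no constant term, its part of degree one does not involve $\Delta$, and its coefficients lie in a finite-dimensional $K$-subspace of $R$. By induction, a coefficient of degree $m$ of $\Delta$ is a sum of products of at most $2m-1$ elements of this subspace. So (3) holds with degree $O(m)$. Adjoining finitely many products to $\{\theta_l\}$ gives degree at most $m$.
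\end{proof}

The norms of the atlas differ from those of any single chart by factors whose logarithms are $O(h)$ in total absolute value. Hence $\sum\sigma_i=O(h)$, and so $|\sigma_i|=O(h)$ for every $i$ by the assumed upper bounds. For the same reason the subspaces $T_i$ have height $O(h)$ in the Grassmannian. We enlarge $F$ inside $\Omega_h$ so that they are defined over $F$. Put $\ol\sigma_i=\lim\sigma_i/h$.

Identify $X_i^\alpha$ with the linear form $dx_i^\alpha/c_i^\alpha$. By an $F$-linear change of one chart we obtain reference variables $X=(X_1,\dots,X_n)$ with $T_{i+1}=\{X_1=\dots=X_i=0\}$. Let $\xi_{ji}\in\Omega$ be the coefficient of $z^j$ in the $i$-th component of the jet of $\xi$ in these variables.

\subsection{Construction of a sheaf of jet polynomials}

We first separate the sets $\Sigma_\alpha$ by algebraic means. Put $\theta(v)=\log\max_l(1,|\theta_l|_v)$. Choose $g_\alpha\in L^*$ such that, whenever $\theta(v)>0$,
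\[
|g_\alpha|_v=1\ \text{ if } v\in\Sigma_\alpha,\qquad \log|g_\alpha|_v\le-\theta(v)\ \text{ if } v\notin\Sigma_\alpha .
\]
Since $\int\theta$ and the genus of $L$ are $O(h)$, Riemann--Roch provides such $g_\alpha$ in $\Omega_h$. Adjoin them to $F$.

Let $W$ be a normal projective model of $F/K$, and let $q=\dim W$. The inclusion $F\subset\Omega$ gives a point of $W(L)$. After blowing up, we have effective Cartier divisors defined as follows. The fractional ideal $\CO(\Theta)$ is generated by $1$ and the $\theta_l$, and
\[
\CO(-G_\alpha)=\CO(-\Theta)+\CO(-\dv_0g_\alpha),\qquad
E_\alpha=G_\alpha+\sum_{\beta\ne\alpha}(\Theta-G_\beta),
\]
where $\dv_0$ is the divisor of zeros. Finally $\CO(-E)=\sum_\alpha\CO(-E_\alpha)$. The open sets $W_\alpha$ on which $E_\alpha=E$ cover $W$. For $\alpha\ne\beta$ we have $E_\alpha+E_\beta\ge\Theta$. So the coefficients of $\phi_{\beta\alpha}$ are regular on $(W_\alpha\cap W_\beta)\setminus E$.

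At our point, $G_\alpha$ has the local height $\min(\theta(v),\log^+|1/g_\alpha|_v)$. This is $0$ on $\Sigma_\alpha$ and $\theta(v)$ elsewhere. Therefore
\begin{equation}\label{EINT}
\text{the local height of $E_\alpha$ vanishes on $\Sigma_\alpha$.}
\end{equation}

The frames $X^\alpha$ on $W_\alpha\setminus E$ define a vector bundle on $W\setminus E$. After blowing up again, it extends to a vector bundle on $W$ in which the spans of $X_1,\dots,X_i$ are subbundles. Fix an ample divisor $A$ on $W$. Cover each $W_\alpha$ by finitely many affine open sets $U$, each labelled by $\alpha$, on which $A$ is principal, $E$ has an equation $s_U$, and the bundle has a frame $X^U$ adapted to the flag. Thus $X^U$ differs from $X^\alpha$ by a matrix that is invertible on $U\setminus E$, and as linear forms
\begin{equation}\label{ETRI}
X_i^U=t_{U,i}X_i+(\text{a combination of }X_1,\dots,X_{i-1}),\qquad t_{U,i}\in F^* .
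\end{equation}

By \eqref{EINT} our point is bounded in $W_\alpha\setminus E=W\setminus E_\alpha$ at the places of $\Sigma_\alpha$. Boundedness can be tested on any finite affine cover \cite[\S2.6]{BG}. So to each $v\in\Sigma_\alpha$ we can assign a set $U(v)$ with label $\alpha$ in such a way that
\begin{equation}\label{EBDD}
\int_{U(v)=U}\log^+|f|=O(1)\quad\text{for each fixed } f\in\CO(U\setminus E).
\end{equation}

Consider the induced substitutions $X^{U'}=\phi_{U'U}(z,X^U)$. Their linear parts in $X^U$ are triangular and invertible on $U\cap U'$. By Lemma \ref{LEMEIS}, after replacing $E$ by a multiple, their coefficients of degree $m$ have poles bounded by $mE$ on $U\cap U'$.

Fix $r\ge1$. Introduce a variable $Y_0$ of weight $1$, and vectors of variables $Y^U_j=(Y^U_{j1},\dots,Y^U_{jn})$ of weight $j$ for $1\le j\le r$. We relate them by
\begin{equation}\label{EGLUE}
\sum_jY^{U'}_jz^j\equiv\phi_{U'U}\Big(Y_0z,\sum_jY_j^Uz^j\Big)\pmod{z^{r+1}} .
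\end{equation}
In the same way they are related to the variables $Y_{ji}$ attached to the reference system $X$. So they all lie in one graded ring $F[Y_0,Y_{ji}]$.

The graded subalgebras $\CO_U[s_U^{-3}Y_0,\ s_U^{-2}Y^U_{ji}]$ agree on overlaps. Indeed, take a term in \eqref{EGLUE} of degree $a$ in $Y_0$ and degree $a'$ in the other variables. If $(a,a')=(0,1)$, its coefficient is regular. Otherwise its pole has order at most $a+a'\le3a+2a'-2$, which the rescaling cancels. Let $\CE_m$ be the part of weight $m$ of the resulting sheaf of algebras on $W$.

Order the variables as $Y_0,Y_{11},\dots,Y_{1n},Y_{21},\dots,Y_{rn}$. On an overlap, each rescaled variable is a unit multiple of its counterpart plus a polynomial in earlier variables. Hence $\CE_m$ has a filtration whose quotients are the line bundles
\begin{equation}\label{EGR}
\CO\Big(\lambda_0D_0+\sum_{j,i}\lambda_{ji}D_i\Big),\qquad \lambda\in\BN^{1+rn},\quad \lambda_0+\sum_{j,i}j\lambda_{ji}=m .
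\end{equation}
Here $D_0=3E$, and $D_i$ has the local equation $s_U^2/t_{U,i}$.

For a Cartier divisor $G$ with equations $f_U$, put
\[
\deg G=-\lim\frac1h\int\log|f_{U(v)}|_v .
\]
This is finite because $F\subset\Omega_h$. By \eqref{ETRI} and \eqref{EBDD}, $\deg D_i=-\ol\sigma_i$ for $i\ge1$.

\subsection{Some numerical results}

Suppose now that $\mu>\mu'$. Fix a rational $\eta>0$ with $\mu'+\eta\deg A<\mu$. For large integers $a$ with $\eta a\in\mathbb Z$, put
\[
G=\eta aA-a\sum_{i=1}^nD_i,\qquad S_m=H^0(W,\CE_m(G))\subset F[Y_0,Y_{ji}] .
\]
We count sections for all $m$ at once. Let $\Lambda=\sum_{j\le r}1/j$ and $\varrho=\exp(-\Lambda/a)$. Give an exponent vector $\lambda$ of weight $m$ the probability $\varrho^m/\Pi$, where $\Pi$ is the normalizing constant. Then $\lambda_0$ and the $\lambda_{ji}$ are independent geometric variables. Put
\[
\|\lambda\|=\lambda_0+\sum_i\Big|\sum_j\lambda_{ji}-a\Big| .
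\]

From now on $o(1)$ refers to letting first $a\to\infty$ and then $r\to\infty$. The constants $c_0,c_1,c_2,c_3>0$ do not depend on $a$ or $r$.

As $a\to\infty$, the variables $\lambda_0/a$ and $\lambda_{ji}/a$ converge, with all moments, to $\mathbf e_0/\Lambda$ and $\mathbf e_{ji}/(j\Lambda)$, where the $\mathbf e$'s are independent standard exponential variables. Since $\sum j^{-2}<\infty$, each moment of $\sum_{j\in J}(\mathbf e_{ji}-1)/j$ is bounded uniformly in the finite set $J$. As $\Lambda\to\infty$ with $r$, every moment of $\|\lambda\|/a$ is $o(1)$. Likewise any sum of distinct variables $\lambda_{ji}/a$ has variance $o(1)$.

\begin{lem}\label{LEMLOW}
We have $\Pi^{-1}\sum_m\varrho^m\dim_KS_m\ge(c_1-o(1))a^q$.
\end{lem}

\begin{proof}
The function $h^0-h^1$ is superadditive in short exact sequences. By \eqref{EGR}, the left side is therefore at least the expectation of $(h^0-h^1)(G_\lambda)$, where
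\[
G_\lambda=\eta aA+\lambda_0D_0+\sum_i\Big(\sum_j\lambda_{ji}-a\Big)D_i .
\]
If $\|\lambda\|\le c_0a$ with $c_0$ small, then $G_\lambda$ is the sum of $\lfloor\eta a/2\rfloor A$ and a globally generated divisor. For large $a$ we get $h^0(G_\lambda)\ge c_1a^q$, and $h^1(G_\lambda)=0$ by Fujita's vanishing theorem \cite{F}. For all $\lambda$ we have the standard bound $h^1(G_\lambda)\le c_2(a+\|\lambda\|)^q$. The event $\|\lambda\|>c_0a$ has probability $o(1)$, so by Cauchy--Schwarz it contributes $o(1)a^q$.
\end{proof}

\begin{lem}\label{LEMCOEF}
There are $K$-subspaces $R_\lambda\subset F$ with $\dim R_\lambda\le c_3(a+\|\lambda\|)^q$ such that the coefficient of $Y^\lambda$ in any element of $S_m$ lies in $R_\lambda$.
\end{lem}

\begin{proof}
Let $|\lambda|=\lambda_0+\sum\lambda_{ji}\le na+\|\lambda\|$. By Lemma \ref{LEMEIS} there is an effective Cartier divisor $\Theta'$, independent of $r$, with the following property. When $Y^U_{ji}$ is written in the reference variables, a coefficient of ordinary degree $l$ has poles bounded by $l\Theta'$. There is no constant term, so $Y^\lambda$ arises only from monomials in $Y_0,Y^U_{ji}$ of ordinary degree at most $|\lambda|$. Hence we can take $R_\lambda=H^0(W,G+|\lambda|(\Theta'+3E))$.
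\end{proof}

\subsection{Orders of vanishing}

Set $Y_0=1$, which is harmless on each $S_m$. For $0\ne\Psi\in\Omega[Y_{ji}]$, expand $\Psi$ in powers of the $Y_{ji}-\xi_{ji}$. Let $\kappa(\Psi)=(\kappa_{ji})$ be the lexicographically smallest exponent that occurs, earlier variables being compared first.

\begin{lem}\label{LEMPROD}
For $0\ne\Psi\in S_m$ we have
\[
\eta a\deg A+\sum_i\ol\sigma_i\Big(a-\sum_j\kappa_{ji}\Big)\ge0 .
\]
\end{lem}

\begin{proof}
Let $f_U$ be an equation of $G$ on $U$. Then $f_U\Psi$ is a polynomial in the $Y^U_{ji}$ with coefficients in $\CO(U\setminus E)$. Let $\xi^U_{ji}$ be the jets of $\xi$ in these variables. By \eqref{ETRI} and \eqref{EGLUE},
\[
Y^U_{ji}-\xi^U_{ji}\equiv t_{U,i}(Y_{ji}-\xi_{ji})
\]
modulo the ideal generated by the earlier differences. So the smallest exponent of $f_U\Psi$ in the $Y^U_{ji}-\xi^U_{ji}$ is again $\kappa(\Psi)$. Its coefficient $\gamma_U$ is related to the leading coefficient $\gamma\ne0$ of $\Psi$ by
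\[
\gamma=\gamma_U\,f_U^{-1}\prod_{j,i}t_{U,i}^{\kappa_{ji}} .
\]
Now $\gamma_U$ is a fixed polynomial in the $\xi^U_{ji}$ over $\CO(U\setminus E)$. By \eqref{EATLAS} and \eqref{EBDD}, $\lim h^{-1}\int\log^+|\gamma_{U(v)}|_v=0$. The product formula for $\gamma$ gives $\deg G+\sum\kappa_{ji}\deg D_i\ge0$, which is the assertion.
\end{proof}

Call $(j,i)$ {\it free\/} if $\xi_{ji}$ is transcendental over the field generated by $F$ and the earlier $\xi_{j'i'}$. If $\Psi$ has coefficients in $F$, then $\kappa_{ji}=0$ for free $(j,i)$. Indeed, the leading coefficient of $\Psi$ with respect to the earlier variables is a nonzero polynomial over that field, so it does not vanish identically at $Y_{ji}=\xi_{ji}$.

For each $l$, the field generated by $F$ and the $\xi_{ji}$ with $j\le l$ contains $\partial_jf_1$ and $\partial_jf_2$ for $j\le l$. So there are at least $2l-q$ free pairs with $j\le l$. At least $l-q$ of them have $i<n$, and for these $\ol\sigma_i\le-\mu$. Write $\mu_i=\max(0,-\ol\sigma_i)$. Summation by parts gives
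\begin{equation}\label{EFREE}
\sum_{(j,i)\ \mathrm{free},\ j\le r}\frac{\mu_i}{j}\ge\mu\Lambda-O(1).
\end{equation}

By Lemma \ref{LEMPROD}, every nonzero $\Psi\in S_m$ has $\kappa(\Psi)\in\CB$, where
\[
\CB=\Big\{\lambda\in\BN^{rn}:\ \frac1a\sum_{(j,i)\ \mathrm{not\ free}}\mu_i\lambda_{ji}\ \ge\ \sum_i\mu_i-\mu'-\eta\deg A\Big\}.
\]
By \eqref{EFREE}, the left side of this inequality has expectation at most $\sum\mu_i-\mu+o(1)$. Its variance is $o(1)$. By the choice of $\eta$,
\begin{equation}\label{EPROB}
\text{the event $\CB$ has probability $o(1)$.}
\end{equation}

It remains to bound the size of a space of polynomials with such orders of vanishing.

\begin{lem}\label{LEMZERO}
Let $\xi\in\Omega^N$, and let $\CB\subset\BN^N$ satisfy $\CB+\BN^N\subset\CB$. Let $R_\lambda\subset\Omega$ be finite-dimensional $K$-subspaces, almost all zero. Let $S\subset\bigoplus R_\lambda Y^\lambda$ be a $K$-subspace such that the lexicographically smallest exponent at $\xi$ of each nonzero element lies in $\CB$. Then
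\[
\dim_KS\le\sum_{\lambda\in\CB}\dim_KR_\lambda .
\]
\end{lem}

\begin{proof}
We use induction on $N$; the case $N=0$ is clear. Write $\lambda=(l,\lambda')$, and let $Y'$ be the last $N-1$ variables. Let $V_{\lambda'}^l$ be the space of polynomials in $\bigoplus_{l'}R_{(l',\lambda')}Y_1^{l'}$ that vanish to order at least $l$ at $\xi_1$. Taking the coefficient of $(Y_1-\xi_1)^l$ identifies $V^l_{\lambda'}/V^{l+1}_{\lambda'}$ with a $K$-subspace $R^l_{\lambda'}\subset\Omega$.

Filter $S$ by the order of vanishing along $Y_1=\xi_1$. The $l$-th quotient embeds in $\bigoplus R^l_{\lambda'}Y'^{\lambda'}$, and its smallest exponents lie in $\{\lambda':(l,\lambda')\in\CB\}$. By induction,
\[
\dim S\le\sum_{(l,\lambda')\in\CB}\dim R^l_{\lambda'} .
\]
Fix $\lambda'$ occurring here, and let $l_0$ be the least $l$ with $(l,\lambda')\in\CB$. The corresponding terms add up to $\dim V^{l_0}_{\lambda'}$. A polynomial divisible by $(Y_1-\xi_1)^{l_0}$ is determined by its coefficients in degrees $\ge l_0$. Hence $\dim V^{l_0}_{\lambda'}\le\sum_{l\ge l_0}\dim R_{(l,\lambda')}$.
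\end{proof}

Apply this to each $S_m$ with the spaces of Lemma \ref{LEMCOEF}. By \eqref{EPROB} and Cauchy--Schwarz,
\[
\Pi^{-1}\sum_m\varrho^m\dim S_m\le c_3\,\BE\big[\mathbf 1_\CB\,(a+\|\lambda\|)^q\big]=o(1)a^q .
\]
This contradicts Lemma \ref{LEMLOW} and proves Proposition \ref{PROP}. \qed

\section{Proof of Theorem \ref{THM2}}

\subsection{The upper bound}

Let $g$ be the genus of $X_K$. The restriction $\mathcal V$ of $\Omega_X(\log D)$ to $X_K$ has rank $2$ and degree $H\cdot X_b>0$. For $m=2a+2g$, the bundle $\Sym^m\mathcal V\otimes\CO(-aH)$ has positive Euler characteristic, so it has a nonzero section. This section extends over $X$ after allowing poles along some fibers. The vanishing of its pullback to $\wt C$ implies a fixed differential equation of order one. If the pullback is nonzero, then
\[
a\,H\cdot C\le m\big(2g(C)-2+i_X(C,D)\big)+O(\deg C).
\]
Taking $a$ large proves part (1).

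\subsection{A Mumford curve}

Let $q\ge4$ be a power of $p$ with $2-2/q>c$, and let $F=\BF_q((\varpi))$. We use a quaternionic lattice in $\mathrm{PGL}_2(F)$. Such lattices and their quotient curves are studied by M. Papikian \cite{P}; we verify the few facts that we need.

Let $a_1\in \mathrm{GL}_2(\BF_q)$ generate a subfield $\BF_{q^2}$ of the matrix algebra, and let $a_2$ be its conjugate by $\mathrm{diag}(\varpi,1)$. The groups $A_i=\BF_q[a_i]^*/\BF_q^*$ are cyclic of order $q+1$. They fix adjacent vertices of the Bruhat--Tits tree, and each permutes the edges at its vertex simply transitively. So they generate a discrete cocompact subgroup $\Gamma=A_1*A_2$, with an edge as fundamental domain \cite{S}.

\begin{lem}\label{LEMCOMM}
The commensurator of $\Gamma$ is dense in $\mathrm{PGL}_2(F)$.
\end{lem}

\begin{proof}
The off-diagonal entries of $a_1$ are nonzero. So $T=\tr(a_1a_2)$ has a simple pole, and $F=\BF_q((1/T))$. By the Cayley--Hamilton identity and its polarization, the $\BF_q[T]$-span $R$ of $1,a_1,a_2,a_1a_2$ is a ring. These four matrices are a basis of $M_2(F)$, since $a_1$ and $a_2$ have no common eigenvector over $\ol F$. Thus $R$ is an order in a quaternion algebra $\mathbb D$ over $\BF_q(T)$, and it is discrete in $M_2(F)$. Units of $R$ have determinant in $\BF_q^*$, so $R^*/\BF_q^*$ is discrete in $\mathrm{PGL}_2(F)$. It contains the cocompact group $\Gamma$, necessarily with finite index. The group $\mathbb D^*$ commensurates $R^*$ and is dense in $\mathrm{GL}_2(F)$.
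\end{proof}

Let $\Gamma_0$ be the kernel of a map $\Gamma\to\mathbb Z/(q+1)$ that is bijective on both $A_i$. It is free of rank $q$. Let $\CH=\PP^1\setminus\PP^1(F)$ be the Drinfeld half plane. Then $\Gamma_0\backslash\CH$ is a smooth projective curve $X_F$ of genus $q$ with totally degenerate stable reduction, and the quotient map $\upsilon:\CH\to X_F$ is a local isomorphism \cite{GP}.

A finite subgroup of $\Gamma$ is conjugate into some $A_i$, and all nontrivial elements of $A_i$ have the same two fixed points. So the tame cyclic cover $X_F\to\Gamma\backslash\CH$ has $n\le4$ branch points, all totally ramified and separable over $F$. If $g'$ is the genus of the quotient, then
\[
2q-2=(q+1)(2g'-2)+qn .
\]
Reducing modulo $q+1$ gives $n=4$, and then $g'=0$. Hence over $F^s$ the curve has an equation
\begin{equation}\label{EKUM}
f^{q+1}=y^{n_0}(y-1)^{n_1}(y-\lambda)^{n_2},
\end{equation}
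totally ramified over $y=0,1,\lambda,\infty$.

Because the reduction is degenerate, $\lambda\notin\ol\BF_p$. Write $\lambda=t^{p^s}$, where $t\in F^s$ is not a $p$-th power, and put $K=\ol\BF_p(t)\subset F^s$. Then \eqref{EKUM} defines a smooth projective curve $X_K$. Let $X\to\PP^1$ be a regular model of it. We use this $t$ and this $y$ to write differential equations. Since $t$ is a $p$-basis of $F^s$, the Taylor homomorphism of $K^s$ extends to $F^s$.

\subsection{Graphs of Frobenius}

Choose $y_0\in\ol\BF_p\setminus\{0,1\}$ and $\zeta\in\CH(F^s)$ with $y(\upsilon(\zeta))=y_0$. Choose a fractional linear function $\varphi$ of $t$ over $\ol\BF_p$ with $|\varphi|<1$. Given a differential equation $\Phi$, let $L/F$ be a finite separable extension that contains $t$, $y_0$, $\zeta$, $\varphi$ and the coefficients of $\Phi$, and over which \eqref{EKUM} holds. The map $y\circ\upsilon$ is \'etale at $\zeta$. So for large $n$ there are points $\zeta_n\to\zeta$ in $\CH(L)$ such that $P_n=\upsilon(\zeta_n)$ satisfies
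\[
y(P_n)=y_0+\varphi^{p^n}.
\]
By \eqref{EKUM}, $P_n\in X_K(K^s)$.

The line bundle $\omega_{X_K}^{q+1}$ is the pullback of $\CO_{\PP^1}(2q-2)$ by $y$. The function $y(P_n)$ has degree $p^n$, and it takes each of the values $0,1,\infty$ at only one point. So the extension $K(P_n)/K$, whose degree divides $q+1$, is ramified at no more than $p^n+O(1)$ places. Therefore
\begin{equation}\label{EFROB}
h(P_n)=\frac{2q-2}{q+1}\,p^n+O(1),\qquad\Delta(P_n)\le\frac q{q+1}\,p^n+O(1).
\end{equation}
These points solve $\partial_1y=0$. We now move them away from the solutions of $\Phi$.

\subsection{Hecke correspondences}

\begin{lem}\label{LEMDENSE}
There is an element $\gamma$ of the commensurator of $\Gamma$ such that $\upsilon(\gamma\zeta_n)$ does not solve $\Phi$ for all large $n$.
\end{lem}

\begin{proof}
Let $Q$ be a power of $p$ larger than the order of $\Phi$. The truncated Taylor homomorphism $\tau_Q:L\to L[z]/z^Q$ is linear over the subfield $L^Q$ of $Q$-th powers, hence continuous. So the points of $X_F(L)$ that do not solve $\Phi$ form an open set. By Lemma \ref{LEMCOMM} it is enough to find a translation $\zeta\mapsto\zeta+\beta$, with $\beta\in F$, such that $\upsilon(\zeta+\beta)$ lies in this set.

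For small $\beta$ we have $y(\upsilon(\zeta+\beta))=\sum\psi_l\beta^l$, with $\psi_l\in L$ and $\psi_1\ne0$. Write $\beta=\sum_{i<Q}\varpi^i\beta_i$, where the $\beta_i$ are $Q$-th powers in $F$. Then
\[
\tau_Q\big(y(\upsilon(\zeta+\beta))\big)=\sum_l\tau_Q(\psi_l)\Big(\sum_{i<Q}\tau_Q(\varpi)^i\beta_i\Big)^l .
\]
Since $\varpi$ is not a $p$-th power in $L$, we have $\partial_1\varpi\ne0$. So the $\tau_Q(\varpi)^i$ form an $L$-basis of $L[z]/z^Q$. Thus the right side is a convergent power series map in $(\beta_i)$ with invertible linear part. Its composite with $\Phi$ is a nonzero convergent power series. Such a series cannot vanish on a product of sets that all accumulate at $0$.
\end{proof}

Fix such a $\gamma$ and let $X'=(\Gamma_0\cap\gamma^{-1}\Gamma_0\gamma)\backslash\CH$. The maps $\upsilon$ and $\upsilon\circ\gamma$ induce finite \'etale maps $\pi_1,\pi_2:X'\to X_F$. The cover $\pi_1$ descends from $F^s$ to $K^s$, because finite \'etale covers of a proper variety do not change under an extension of separably closed fields. Then $\pi_2$ descends too. Indeed, the tangent space of $\mathrm{Hom}(X',X_{K^s})$ at $\pi_2$ is $H^0(\pi_2^*\omega_{X_F}^{-1})=0$, so $\pi_2$ is an isolated \'etale point of this scheme.

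Let $R_n\in X'(K^s)$ be the image of $\zeta_n$. Then $\pi_1(R_n)=P_n$, and we put $Q_n=\pi_2(R_n)=\upsilon(\gamma\zeta_n)$. Both maps pull the canonical bundle back to $\omega_{X'}$, so $h(Q_n)=h(P_n)+O(1)$. By Riemann--Hurwitz and the Chevalley--Weil theorem \cite[\S10.3]{BG} for $\pi_1$, we have $\Delta(Q_n)\le\Delta(P_n)+O(1)$. Now \eqref{EFROB} gives
\[
h(Q_n)-c\,\Delta(Q_n)\ge\frac{2q-2-cq}{q+1}\,p^n-O(1)\longrightarrow\infty .
\]
By Lemma \ref{LEMDENSE}, $Q_n$ does not solve $\Phi$ for large $n$. This proves part (2). \qed

\end{document}
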